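\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thmi}{Theorem}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cl}{C^{\ell^1}}
\newcommand{\hl}{H^{\ell^1}}
\newcommand{\rh}{\overline{H}{}^{\ell^1}}
\newcommand{\lf}{\mathrm{lf}}
\newcommand{\ls}{\mathrm{ls}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\id}{Id}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\hull}{hull}

\title[Random cutting of chains]{Random cutting of chains,\\ with applications to $\ell^1$-homology and\\ the simplicial volume of open manifolds}
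\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov's Vanishing and Finiteness Theorems bound the simplicial volume of an open manifold from above. Frigerio and Moraschini proved these theorems in detail, deduced that a product of three tame open PL manifolds has zero simplicial volume, and left open the case of two factors.

We extend the vanishing to three arbitrary open factors and to every degree, and we show that the number three is optimal. For two tame factors with amenable ends, and in some greater generality, the product inequalities of the closed case hold. For open hyperbolic surfaces of finite area we obtain $\|\Sigma_1\times\Sigma_2\|=6\chi(\Sigma_1)\chi(\Sigma_2)$, so the product of two once-punctured tori has simplicial volume $6$. We also prove the Proportionality Principle for arithmetic quotients of split groups of rank two.

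The main tool is a procedure which cuts chains on a tree along a random set of vertices. It shows that, in degrees at least three, reduced $\ell^1$-homology is additive for graphs of groups with amenable edge groups.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{The simplicial volume of open manifolds}
A manifold is \emph{open} if it is connected, non-compact and without boundary, and an open manifold is \emph{tame} if it is the interior of a compact manifold. All our manifolds are oriented. The $\ell^1$-norm of real singular chains induces a seminorm $\|\cdot\|_1$, possibly infinite, on the locally finite homology $H^\lf_*(X)$ of a space $X$. The \emph{simplicial volume} $\|M\|$ of an open manifold $M$ is the seminorm of its fundamental class \cite{Gro82}.

The main general results on this seminorm are Gromov's Vanishing and Finiteness Theorems. Frigerio and Moraschini proved them by diffusing chains on multicomplexes \cite[Theorems 9 and 10]{FM}, and Ivanov \cite{Iva20} later weakened the assumptions on both the space and the cover. For tame manifolds, L\"oh \cite{Loh08} characterized finiteness in terms of $\ell^1$-homology. Lower bounds are harder to obtain, and the difficulty already appears for products.

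\subsection*{The product of three open manifolds}
Gromov stated that the simplicial volume of a product of three open manifolds vanishes \cite[page 59]{Gro82}. A detailed proof for tame PL factors is given in \cite[Theorem 14]{FM}, and that argument applies to the top two degrees of locally finite homology. We remove these restrictions. Throughout, a \emph{space} is a locally compact separable ANR, for instance a topological manifold or a countable locally finite CW complex.

\begin{thmi}\label{three}
Let $X_1,X_2,X_3$ be connected non-compact spaces. Then $\|h\|_1=0$ for every $k\geq 0$ and every $h\in H^\lf_k(X_1\times X_2\times X_3)$. In particular, the product of any three open manifolds has zero simplicial volume.
\end{thmi}

\subsection*{The product of two open manifolds}
The simplicial volume of a product of two open manifolds can be zero, as for $\R^2$, or infinite \cite[Example 5.5]{LS09a}. Frigerio and Moraschini point out that no such product is known to have positive finite simplicial volume. They record as a long-standing problem the computation of $\|\Sigma\times\Sigma\|$ for the once-punctured torus $\Sigma$, where even positivity was unknown \cite[Question 8]{FM}. The next two theorems are our main results.

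\begin{thmi}[Product Theorem]\label{product}
Let $M,N$ be open manifolds of dimensions $m,n\geq 2$ with finite simplicial volume, which are the interiors of compact manifolds $\ov M,\ov N$. Suppose that:
\begin{enumerate}
\item for every component $F$ of $\partial\ov M$, the map $\pi_1(F)\to\pi_1(\ov M)$ has amenable kernel or amenable image;
\item for every component $F$ of $\partial\ov N$, the map $\pi_1(F)\to\pi_1(\ov N)$ has amenable image.
\end{enumerate}
Then
$$
\|M\|\cdot\|N\|\ \leq\ \|M\times N\|\ \leq\ \binom{m+n}{m}\|M\|\cdot\|N\|\ .
$$
\end{thmi}

The upper bound is standard, and the lower bound is new. By L\"oh's finiteness criterion, all the hypotheses hold if $m,n\geq2$ and the boundary components of $\ov M$ and $\ov N$ have amenable fundamental groups. Hence the product of any two open hyperbolic manifolds of finite volume has positive finite simplicial volume. For surfaces we find the exact value.

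\begin{thmi}\label{surfaces}
Let $\Sigma_1,\Sigma_2$ be open surfaces of finite type with negative Euler characteristic. Then
$$
\|\Sigma_1\times\Sigma_2\|=6\,\chi(\Sigma_1)\,\chi(\Sigma_2)\ .
$$
In particular, $\|\Sigma\times\Sigma\|=6$ for the once-punctured torus $\Sigma$.
\end{thmi}

It is also asked in \cite{FM} whether positivity passes from two open manifolds to their product. Applying Theorems \ref{three} and \ref{surfaces} to the factors $\Sigma\times\Sigma$ and $\Sigma$, for which $\|\Sigma\|=2$, we get a negative answer even among manifolds with finite simplicial volume.

\begin{cori}
There are tame open manifolds $M,N$ with $\|M\|=6$, $\|N\|=2$ and $\|M\times N\|=0$. Taking them in either order shows that neither (1) nor (2) can be dropped from Theorem \ref{product}.
\end{cori}

\subsection*{Locally symmetric spaces of $\Q$-rank two}
Let $X$ be a symmetric space of non-compact type. There are closed manifolds $M_0$ covered by $X$ \cite{Bor63}, and the ratio $c(X)=\|M_0\|/\vol(M_0)$ is independent of $M_0$ \cite{Gro82} and positive \cite{LS06,Buc07}. Among non-compact arithmetic quotients of $X$, positivity or proportionality is known for many of $\Q$-rank one \cite{LS09b,BKK14,KK15}. L\"oh and Sauer proved vanishing in $\Q$-rank at least three, and left $\Q$-rank two open \cite{LS09a}. We settle the split case.

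\begin{thmi}\label{split}
Let $\mathbf G$ be a connected semisimple $\Q$-group which is split over $\Q$ and has rank two, and let $X$ be the symmetric space of $\mathbf G(\R)$. Let $\Gamma<\mathbf G(\Q)$ be a torsion-free arithmetic subgroup preserving the orientation of $X$. Then
$$
\|\Gamma\backslash X\|=c(X)\cdot\vol(\Gamma\backslash X)>0\ .
$$
\end{thmi}

This applies, for example, to the torsion-free subgroups of finite index in $\mathrm{SL}_3(\Z)$ and in $\mathrm{Sp}_4(\Z)$.

\subsection*{Amenable splittings and the Additivity Theorem}
A locally finite fundamental cycle of finite norm defines a class in $\ell^1$-homology. For a tame manifold this class is unique only up to classes coming from the boundary, so lower bounds require some control of the $\ell^1$-homology of the boundary. It is enough to control \emph{reduced} $\ell^1$-homology $\rh_*$, the quotient of $\ell^1$-homology by the classes of seminorm zero.

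\begin{thmi}[Additivity Theorem]\label{additivity}
Let a countable group $G$ act without inversions on a countable tree, with amenable edge stabilizers. Let $G_i$, $i\in I$, be the stabilizers of a set of representatives for the orbits of vertices. Then for every $n\geq3$ the inclusions induce an isometric isomorphism
$$
\bigoplus_{i\in I}\rh_n(G_i)\ \longrightarrow\ \rh_n(G)\ ,
$$
where the left-hand side is the $\ell^1$-sum. In particular, $\rh_n$ vanishes on free groups for $n\geq 3$.
\end{thmi}

That this map is an isometric embedding is the homological counterpart of a theorem of Bucher, Burger, Frigerio, Iozzi, Pagliantini and Pozzetti \cite{BBF}. Our contribution is surjectivity.

The Vanishing Theorem for amenable covers \cite[Corollary 7]{FM} and its refinement in \cite{Fri19} concern classes coming from ordinary homology. For covers of multiplicity two we can treat all $\ell^1$-classes.

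\begin{cori}\label{covers}
If a connected space $X$ has an amenable open cover of multiplicity at most $2$, then $\rh_n(X)=0$ for every $n\geq3$.
\end{cori}

Both numerical bounds are sharp (Remark \ref{sharp}).

\subsection*{Random cutting of chains}
Given a tuple of points in a tree, we cut the tree at a random set of vertices of density $t$ and project the tuple onto each piece. For $t=1$ this is essentially the construction of \cite{BBF}. For $t\to0$ it approximates the identity, in analogy with Haagerup's multipliers on free groups \cite{Haa79}. For a fixed $t>0$, a tuple of at least three points becomes a tuple of uniformly bounded expected size. This turns an unbounded chain homotopy into a bounded one.

Two further ideas have close precedents. To prove Theorem \ref{product} we show that a cup product vanishes on $\ell^1$-cycles, by writing approximations of one factor as summable families of cocycles. Bucher and Frigerio \cite{BF26} use such a decomposition of the volume cocycle to show that it annihilates cup products; see \cite{BM18,Heu20,AB22} for earlier vanishing results on free groups. To prove Theorems \ref{surfaces} and \ref{split} we compare with the Lipschitz simplicial volume, as L\"oh and Sauer did for Hilbert modular varieties \cite{LS09b}.

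\section{$\ell^1$-homology of spaces and groups}

In this section we fix notation and state the known results that we need. Coefficients are real, and groups, $G$-sets and trees are countable. We write $\cl_*(X)$ for the $\ell^1$-completion of the singular chain complex of $X$ and $\hl_*(X)$ for its homology. The dual complex is the complex $C^*_b(X)$ of bounded cochains. For any complex of Banach spaces, reduced homology is the space of cycles modulo the closure of the boundaries. An open cover of $X$ is \emph{amenable} if the fundamental group of each component of each of its members has amenable image in $\pi_1(X)$.

Let $S$ be a non-empty $G$-set. We denote by $C_n(S)$ the vector space generated by the symbols $[x_0,\dots,x_n]$, $x_i\in S$, subject to being alternating in the $x_i$. A symbol with a repeated entry is zero, and the other symbols are called \emph{simplices}. We use the usual boundary operator and the $\ell^1$-norm in which every simplex has norm one.

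Let $D_*(G,S)$ be the completion of the coinvariants $C_*(S)_G$ in the quotient norm. Its dual is the complex of bounded invariant alternating cochains on $S$. A bounded equivariant map $C_n(S)\to C_k(S)$ induces a map $D_n(G,S)\to D_k(G,S)$ of no larger norm. The homology of $D_*(G,G)$ is $\hl_*(G)$.

Suppose that $X$ is connected, with universal covering $\wt X$ and $G=\pi_1(X)$. Since $G$ acts freely on $\wt X$, there are equivariant maps of sets $\rho\colon\wt X\to S$. Applying $\rho$ to the vertices of a lift of a singular simplex gives a norm non-increasing chain map
$$
\rho_*\colon\cl_*(X)\to D_*(G,S)\ ,
$$
with dual $\rho^*$. The prism operator is a bounded homotopy between the maps given by two choices of $\rho$. After alternation, it does the same for two equivariant maps $G\to S$.

\begin{thm}\label{known}
Let $S$ be a non-empty $G$-set with amenable stabilizers.
\begin{enumerate}
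\item Every equivariant map $G\to S$ induces an isometric isomorphism from $\hl_*(G)$ to $H_*(D_*(G,S))$. In particular, $\hl_n(G)=0$ for $n\geq1$ if $G$ is amenable.
\item If $G=\pi_1(X)$, then $\rho_*$ and $\rho^*$ induce isometric isomorphisms in homology and cohomology. In particular, $\hl_*(X)\cong\hl_*(G)$.
\item A map between connected spaces which is surjective on fundamental groups, with amenable kernel, induces an isometric isomorphism on $\hl_*$.
\end{enumerate}
\end{thm}

For the cohomological versions of these statements see \cite[Chapters 4 and 5]{Fri17} and \cite[Theorem 5]{FM}; part (3) is Gromov's Mapping Theorem. The homological versions follow from L\"oh's translation principle \cite[Theorem 1.1]{Loh08}: a morphism of Banach chain complexes induces an isometric isomorphism in homology if its dual does so in cohomology.

\section{Random cutting of chains}\label{cutting}

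Let $T$ be a tree with at least one edge, not necessarily locally finite. We assume that its vertices are partitioned into two sets $S$ and $V$, that every edge joins $S$ to $V$, and that a group $G$ acts on $T$ preserving both sets. No assumption on stabilizers is made in this section.

For a simplex $\sigma\in C_n(S)$, let $\hull(\sigma)$ be the smallest subtree containing its vertices, and let $d(\sigma)$ be the cardinality of $S\cap\hull(\sigma)$. A linear map $f$ from $C_n(S)$ to a normed space has \emph{linear growth} if there is a constant $C$ such that $\|f(\sigma)\|\leq C\,d(\sigma)$ for all simplices $\sigma$.

\subsection{Cutting along a set of vertices}
For a subtree $D$, let $\pi_D\colon T\to D$ be the nearest point projection. We will use repeatedly that $\pi_D$ is constant on every connected set meeting $D$ in at most one point.

Let $Z\subseteq S$. A \emph{$Z$-block} is the closure of a component of $T\setminus Z$. Every edge lies in exactly one block, and a point of $Z$ lying in a block is a leaf of that block. If $D$ is a block and $x\notin D$, then $\pi_D(x)\in Z$. Therefore $\pi_D(S)\subseteq S$, and $\pi_D$ induces a chain map of $C_*(S)$.

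\begin{defn}
For a simplex $\sigma$ of dimension at least $1$ we set
$$
Q_Z\sigma=\sum_D\pi_D\sigma\ ,
$$
where $D$ ranges over the $Z$-blocks.
\end{defn}

A block containing no edge of $L=\hull(\sigma)$ contributes zero. For the other blocks, the subtrees $D\cap L$ are the closures of the components of $L\setminus Z$, and $\pi_D=\pi_{D\cap L}$ on $L$. So the sum is finite and depends only on $Z\cap L$. Since each $\pi_D$ is a chain map, $\partial Q_Z=Q_Z\partial$ on $C_n(S)$ for $n\geq2$.

The $S$-blocks are the closed stars of the vertices $v\in V$. We write $\pi_v$ for the projection onto the star of $v$, and $S_v$ for the set of neighbours of $v$.

\begin{lemma}\label{oneblock}
Let $Z\subseteq S$ and let $\sigma$ be an $n$-simplex.
\begin{enumerate}
\item If $n\geq1$, then $Q_SQ_Z\sigma=Q_S\sigma$.
\item If $n\geq2$, then $\pi_D\sigma\neq0$ for at most one $Z$-block $D$.
\end{enumerate}
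\end{lemma}
\begin{proof}
The star of $v\in V$ lies in exactly one $Z$-block $D$, and $\pi_v\pi_D=\pi_v$. It shares no edge with any other $Z$-block $D'$, so $\pi_v\pi_{D'}$ is constant. This gives (1).

Let $D\neq D'$ be $Z$-blocks. There is $z\in Z$ such that $D\setminus\{z\}$ and $D'\setminus\{z\}$ lie in distinct components $U,U'$ of $T\setminus\{z\}$. Then $\pi_D$ is constant on $T\setminus U$ and $\pi_{D'}$ is constant on $T\setminus U'$. These two sets cover $T$, so for $n\geq2$ one of them contains two vertices of $\sigma$. Thus $\pi_D\sigma=0$ or $\pi_{D'}\sigma=0$.
\end{proof}

\subsection{Cutting at random}
Fix $0<t\leq1$, and let $Z$ contain each element of $S$ independently with probability $t$. For a simplex $\sigma$ of positive dimension we set
$$
P_t\sigma=\mathbb E\,(Q_Z\sigma)=\sum_{Z\subseteq S\cap\hull(\sigma)}t^{|Z|}(1-t)^{d(\sigma)-|Z|}\,Q_Z\sigma\ .
$$
This defines equivariant linear maps $P_t\colon C_n(S)\to C_n(S)$ for $n\geq1$, with $P_1=Q_S$.

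\begin{prop}\label{Pt}
On $C_n(S)$, $n\geq2$, the following hold.
\begin{enumerate}
\item $\partial P_t=P_t\partial$, $P_1P_t=P_1$ and $\|P_t\|\leq1$.
\item $\|P_t\sigma-\sigma\|_1\leq2t\,d(\sigma)$ for every simplex $\sigma$.
\item If $f$ has linear growth, then $f\circ P_t$ is bounded.
\end{enumerate}
\end{prop}
\begin{proof}
Part (1) follows by averaging $\partial Q_Z=Q_Z\partial$ and Lemma \ref{oneblock}. For (2), note that $Q_Z\sigma=\sigma$ unless $Z$ meets $\hull(\sigma)$, which happens with probability at most $t\,d(\sigma)$.

For (3), let $\sigma=[x_0,\dots,x_n]$ and let $o$ be the median of $x_0,x_1,x_2$. Suppose that $Q_Z\sigma\neq0$, so that $Q_Z\sigma=\pi_D\sigma$ for a single block $D$. We claim that $o\in D$. Otherwise $D$ would lie in a component $U$ of $T\setminus\{o\}$. Such a component contains at most one of $x_0,x_1,x_2$, and $\pi_D$ is constant on $T\setminus U$, so we would have $\pi_D\sigma=0$.

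It follows that $[o,\pi_Dx_i]$ is an initial segment of $[o,x_i]$ contained in $D$, so its interior misses $Z$. Let $r_i$ be the number of points of $S$ in $(o,\pi_Dx_i]$, and set $r_i=0$ when $Q_Z\sigma=0$. If $r_i\geq k\geq 1$, then the first $k-1$ points of $S$ in $(o,x_i]$ are not in $Z$. Hence
$$
\mathbb E\,(r_i)\leq\sum_{k\geq1}(1-t)^{k-1}=\frac1t\ .
$$
The hull of $\pi_D\sigma$ lies in the union of the segments $[o,\pi_Dx_i]$, so $d(\pi_D\sigma)\leq1+\sum_ir_i$. If $C$ is the growth constant of $f$, we conclude that
$$
\|f(P_t\sigma)\|\leq C\left(1+\frac{n+1}{t}\right)\ ,
$$
and this bound does not depend on $\sigma$.
\end{proof}

\begin{lemma}\label{homotopy}
There are equivariant maps $h\colon C_n(S)\to C_{n+1}(S)$, $n\geq0$, of linear growth, such that $\id-P_1=\partial h+h\partial$ in every positive degree.
\end{lemma}
\begin{proof}
Set $R=\id-P_1$ in positive degrees and $R=0$ in degree zero. If $x=s_0,s_1,\dots,s_k=y$ are the consecutive points of $S$ on the segment from $x$ to $y$, then $P_1[x,y]=\sum_j[s_{j-1},s_j]$. So $R$ is a chain map. By this formula and Proposition \ref{Pt}(1), $\|R\sigma\|_1\leq d(\sigma)$ in every degree.

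Put $h=0$ in degree zero. For $\sigma=[x_0,\dots,x_n]$ with $n\geq1$, the chain $u=R\sigma-h\partial\sigma$ is a cycle by induction, and we define
$$
h\sigma=\frac1{n+1}\sum_{i=0}^n x_i*u\ ,\qquad\text{where}\quad x*[y_0,\dots,y_n]=[x,y_0,\dots,y_n]\ .
$$
This expression is alternating and equivariant, and $\partial h\sigma=u$. The hull of a face of $\sigma$ lies in $\hull(\sigma)$. Therefore $\|h\sigma\|_1\leq c_n\,d(\sigma)$, where $c_0=0$ and $c_n=1+(n+1)c_{n-1}$.
\end{proof}

\subsection{Summable decompositions of cocycles}
The next lemma is needed only for the Product Theorem. Give $\R[V]$ the $\ell^1$-norm, and let $\varepsilon\colon\R[V]\to\R$ be the sum of the coefficients.

\begin{lemma}\label{lift}
Let $n\geq2$ and let $\psi\colon C_n(S)\to\R$ be a bounded invariant cocycle. For every $0<t\leq1$ there is a bounded equivariant linear map $\Theta_t\colon C_n(S)\to\R[V]$ such that $\Theta_t\circ\partial=0$ and $\varepsilon\circ\Theta_t=\psi\circ P_t$.
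\end{lemma}
\begin{proof}
For an $(n-1)$-simplex $\tau$, let $\mu_\tau\in\R[V]$ be the uniform probability on the non-empty finite set $V\cap\hull(\tau)$, and put $\Phi(\tau)=\psi(h\tau)\mu_\tau$. For an $n$-simplex $\sigma$, put
$$
\Theta(\sigma)=\sum_{v\in V}\psi(\pi_v\sigma)\,v+\Phi(\partial\sigma)\ .
$$
The map $\Theta$ is equivariant. It vanishes on boundaries, because the $\pi_v$ are chain maps and $\psi$ is a cocycle. It has linear growth by Lemmas \ref{oneblock}(2) and \ref{homotopy}. Moreover
$$
\varepsilon\Theta=\psi P_1+\psi h\partial=\psi-\psi\partial h=\psi\ .
$$
By Proposition \ref{Pt}, $\Theta_t=\Theta\circ P_t$ has the required properties.
\end{proof}

\section{The Additivity Theorem}

We now apply random cutting to actions with amenable edge stabilizers, for which chains on the set of edges compute $\ell^1$-homology.

\begin{proof}[Proof of Theorem \ref{additivity}]
We may assume that the tree has an edge. Let $T$ be its barycentric subdivision, $V$ the set of original vertices and $S$ the set of midpoints. Let $v_i\in V$ be the chosen vertex with stabilizer $G_i$. Consider the natural chain map
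$$
\iota\colon E_*=\bigoplus_{i\in I}D_*(G_i,S_{v_i})\longrightarrow D_*=D_*(G,S)\ ,
$$
where the sum is the $\ell^1$-sum. Both the cycles and the closure of the boundaries of $E_*$ are the $\ell^1$-sums of the corresponding subspaces of the summands. So by Theorem \ref{known}(1), applied to orbit maps based in $S_{v_i}$, the map induced by $\iota$ on reduced homology is isometrically identified with the map in the statement.

Call a simplex \emph{small} if its vertices lie in some $S_v$. In positive dimension such a $v$ is unique. Hence, for $n\geq1$, the map $\iota$ identifies $E_n$ isometrically with the closed span of the small simplices in $D_n$. For $n\geq2$, the operator $P_1$ induces a norm non-increasing projection of $D_n$ onto $E_n$, and these projections commute with $\partial$. Thus, for $n\geq3$, it induces a norm non-increasing left inverse of $\iota$ on reduced homology.

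It remains to see that this is also a right inverse. Let $n\geq3$. By Proposition \ref{Pt}(1) and Lemma \ref{homotopy}, on $C_n(S)$ we have
$$
P_t-P_1=(\id-P_1)P_t=\partial\,(hP_t)+(hP_t)\,\partial\ .
$$
By Proposition \ref{Pt}(3), $hP_t$ is bounded in degrees $n$ and $n-1$. This is where $n\geq3$ is used. The identity therefore holds on $D_n$, and for every cycle $z\in D_n$ the difference $P_tz-P_1z$ is a boundary.

The operators $P_t$ have norm at most one, and by Proposition \ref{Pt}(2) they converge to the identity on a dense subspace of $D_n$ as $t\to0$. So $P_tz\to z$, and $z-P_1z$ lies in the closure of the boundaries.
\end{proof}

Combining this with Theorem \ref{known}(1), and subdividing to remove inversions, we get the following.

\begin{cor}\label{amenabletree}
If $G$ acts on a tree with amenable vertex stabilizers, then $\rh_n(G)=0$ for every $n\geq3$.
\end{cor}

\begin{proof}[Proof of Corollary \ref{covers}]
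We may assume that the cover $\{U_i\}$ is countable. Let $\wt U_i\subseteq\wt X$ be the preimage of $U_i$. Form the graph with one vertex for each component of each $\wt U_i$, and one edge for each component of each $\wt U_i\cap\wt U_j$, $i<j$. There are no triple intersections, so we have the Mayer--Vietoris sequence
$$
0=H_1(\wt X)\to\bigoplus_{i<j}H_0(\wt U_i\cap\wt U_j)\to\bigoplus_iH_0(\wt U_i)\to H_0(\wt X)\to0\ .
$$
Hence the graph is a tree. The group $\pi_1(X)$ acts on it. Each vertex stabilizer is the image of the fundamental group of a component of some $U_i$, so Corollary \ref{amenabletree} applies.
\end{proof}

\section{Locally summable chains}

In this section we express the seminorm on locally finite homology through $\ell^1$-homology. The arguments are elementary. They extend to arbitrary spaces the point of view taken for manifolds in \cite[Section 6]{Loh08}. An \emph{exhaustion} of $X$ is an increasing sequence $K_1,K_2,\dots$ of compact sets such that every compact subset of $X$ lies in some $K_j$.

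\subsection{A formula for the seminorm}

\begin{defn}
A formal sum $\sum_\sigma a_\sigma\sigma$ of singular $n$-simplices of $X$ is \emph{locally summable} if, for every compact $K\subseteq X$, the sum of the $|a_\sigma|$ over the simplices meeting $K$ is finite.
\end{defn}

The usual boundary formula converges absolutely on such chains. They form a complex $C^\ls_*(X)$ containing both $C^\lf_*(X)$ and $\cl_*(X)$. If $a$ is a class in $H^\lf_*(X)$ or in $\hl_*(X)$, we write $a^\ls$ for its image in the homology $H^\ls_*(X)$ of this complex.

\begin{prop}\label{formula}
For every $h\in H^\lf_n(X)$ we have
$$
\|h\|_1=\inf\big\{\|a\|_1\ :\ a\in\hl_n(X),\ a^\ls=h^\ls\big\}\ ,
$$
where $\inf\emptyset=+\infty$.
\end{prop}
\begin{proof}
A locally finite representative of $h$ of finite norm is an $\ell^1$-cycle, and this gives the inequality $\geq$.

Conversely, let $z$ be a locally finite representative of $h$, and let $c$ be an $\ell^1$-cycle with $c=z+\partial b$ for some $b\in C^\ls_{n+1}(X)$. Fix $\eta>0$ and an exhaustion, and put $K_0=\emptyset$. The terms of $b$ which meet $K_j$ but not $K_{j-1}$ are summable, so we can select finitely many of them in such a way that the others have total norm less than $2^{-j}\eta$. This gives $b=b'+b''$ with $b'$ locally finite and $\|b''\|_1<\eta$. Then $z+\partial b'=c-\partial b''$ is a locally finite representative of $h$ of norm at most $\|c\|_1+(n+2)\eta$.
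\end{proof}

\subsection{A Vanishing Theorem}
The following criterion involves no cover and no restriction on the degree.

\begin{thm}\label{vanishing}
Suppose that a connected non-compact space $X$ has an exhaustion such that every $W_j=X\setminus K_j$ is connected and $\pi_1(W_j)\to\pi_1(X)$ is surjective with amenable kernel. Then $\|h\|_1=0$ for all $h\in H^\lf_*(X)$.
\end{thm}
\begin{proof}
By Theorem \ref{known}(3), the complexes $A^j=\cl_*(X)/\cl_*(W_j)$ are acyclic. The maps $A^{j+1}\to A^j$ are surjective, and the inverse limit is $C^\ls_*(X)$.

Let $(z_j)$ be a cycle in the limit, and suppose that $b_j\in A^j$ satisfies $\partial b_j=z_j$. Choose $b'\in A^{j+1}$ with $\partial b'=z_{j+1}$. Its image in $A^j$ differs from $b_j$ by a cycle, hence by a boundary. Correcting $b'$ by a boundary, we obtain a primitive $b_{j+1}$ of $z_{j+1}$ which maps to $b_j$. By induction, $(z_j)$ is a boundary. So $H^\ls_*(X)=0$, and we may take $a=0$ in Proposition \ref{formula}.
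\end{proof}

\begin{proof}[Proof of Theorem \ref{three}]
Let $X=X_1\times X_2\times X_3$, and let $W$ be the complement of a product $L_1\times L_2\times L_3$ of compact sets. We show that the preimage $\wt W$ of $W$ in $\wt X=\wt X_1\times\wt X_2\times\wt X_3$ is connected and simply connected. Then $W$ is connected and $\pi_1(W)\to\pi_1(X)$ is an isomorphism, so Theorem \ref{vanishing} applies.

Let $E_i\subseteq\wt X_i$ be the preimage of $X_i\setminus L_i$, which is open and non-empty. The set $F=(E_2\times\wt X_3)\cup(\wt X_2\times E_3)$ is connected, because every slice $\{e_2\}\times\wt X_3$ meets every slice $\wt X_2\times\{e_3\}$. For each component $C$ of $E_1$ put
$$
U_C=(\wt X_1\times F)\cup(C\times\wt X_2\times\wt X_3)\ .
$$
By van Kampen's theorem, $\pi_1(U_C)$ is the pushout of the two projections of $\pi_1(C)\times\pi_1(F)$ onto its factors, so it is trivial. The open sets $U_C$ cover $\wt W$, and any two distinct ones intersect in the connected set $\wt X_1\times F$. A second application of van Kampen's theorem concludes the proof.
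\end{proof}

\subsection{Tame manifolds}
We call a locally finite fundamental cycle \emph{summable} if it has finite norm.

\begin{lemma}\label{compare}
Let $Q$ be a compact $n$-manifold, and let $O,O'$ be connected open subsets of its interior, both containing a compact set $K$. If $c,c'$ are summable fundamental cycles of $O,O'$, then $[c]-[c']\in\hl_n(Q)$ lies in the image of $\hl_n(Q\setminus K)$.
\end{lemma}
\begin{proof}
The terms of $c$ which meet $K$ form a finite cycle of the pair $(Q,Q\setminus K)$, inducing the local orientation at each point of $K$. The same holds for $c'$. These two relative cycles are homologous by \cite[Lemma 3.27]{Hat02}. So for some finite chain $b$, the $\ell^1$-cycle $c-c'-\partial b$ is supported in $Q\setminus K$.
\end{proof}

\begin{prop}\label{tame}
Let the open $n$-manifold $M$ be the interior of a compact manifold $\ov M$, let $i\colon\partial\ov M\to\ov M$ be the inclusion, and let $c$ be a summable fundamental cycle of $M$. Then the class of every summable fundamental cycle of $M$ lies in
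$$
[c]+i_*\hl_n(\partial\ov M)\ \subseteq\ \hl_n(\ov M)\ ,
$$
and $\|M\|$ is the infimum of the seminorm on this affine subspace. In particular, if $\rh_n(\partial\ov M)=0$ then $\|M\|=\|[c]\|_1$.
\end{prop}
\begin{proof}
The first assertion is Lemma \ref{compare}, with $K$ the complement of an open collar. It shows that $\|M\|$ is at least the infimum.

For the converse, note that the homotopy equivalence $M\to\ov M$ is isometric on $\ell^1$-homology. Identify a closed neighbourhood of infinity in $M$ with $\partial\ov M\times[0,\infty)$. If $w$ is an $\ell^1$-cycle of $\partial\ov M$, then the sum of the prisms $w\times[k,k+1]$, $k\geq0$, is locally summable, and its boundary is $\pm w\times\{0\}$. So every class in the affine subspace has the same image as the fundamental class in $H^\ls_n(M)$, and Proposition \ref{formula} applies.
\end{proof}

\section{Proof of the Product Theorem}

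Let $M,N$ be as in Theorem \ref{product}, and let $p_M,p_N$ be the projections of $\ov M\times\ov N$. The boundary of $\ov M\times\ov N$ is the connected manifold
$$
Y=A\cup B\ ,\qquad A=\partial\ov M\times\ov N\ ,\qquad B=\ov M\times\partial\ov N\ .
$$
The fundamental groups of the components of $A\cap B$ need not be amenable, so we use Lemma \ref{lift} in place of the Additivity Theorem.

\begin{prop}\label{cup}
Let $\alpha\in C^m_b(\ov M)$ and $\beta\in C^n_b(\ov N)$ be cocycles, and suppose that $\alpha$ vanishes on the $\ell^1$-cycles of $\partial\ov M$. Then $\omega=p_M^*\alpha\cup p_N^*\beta$ vanishes on every cycle $w\in\cl_{m+n}(Y)$.
\end{prop}
\begin{proof}
Let $G=\pi_1(Y)$, and let $\wt A,\wt B\subseteq\wt Y$ be the preimages of $A,B$. Let $V$ and $S$ be the sets of components of $\wt A$ and of $\wt B$, respectively. Let $T$ be the graph on $V\sqcup S$ with one edge for each component of $\wt A\cap\wt B$. This intersection is collared in $\wt A$ and in $\wt B$, so the Mayer--Vietoris sequence shows that $T$ is a tree, as in the proof of Corollary \ref{covers}. We are in the setting of Section \ref{cutting}. Fix an equivariant map $\rho\colon\wt Y\to S$.

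\smallskip
\emph{Step 1: we represent $p_N^*\beta$ on $S$.}
Let $\wt N$ be the universal covering of $\ov N$, and let $S'$ be the set of its boundary components. By hypothesis (2), $\pi_1(\ov N)$ acts on $S'$ with amenable stabilizers. Choose an equivariant map $\rho'\colon\wt N\to S'$. By Theorem \ref{known}(2), $\beta$ is boundedly cohomologous to $(\rho')^*\psi'$ for some bounded invariant cocycle $\psi'$ on $C_n(S')$.

A lift $\wt p\colon\wt Y\to\wt N$ of $p_N|_Y$ sends $\wt B$ into $\partial\wt N$. It therefore induces a map $f\colon S\to S'$, equivariant with respect to $G\to\pi_1(\ov N)$. Set $\psi=f^*\psi'$. Both $f\rho$ and $\rho'\wt p$ are equivariant maps $\wt Y\to S'$, so $p_N^*\beta|_Y$ is boundedly cohomologous to $\rho^*\psi$. Coboundaries of bounded cochains vanish on $w$, hence
\begin{equation}\label{limit}
\omega(w)=\big(p_M^*\alpha\cup\rho^*\psi\big)(w)=\lim_{t\to0}\big(p_M^*\alpha\cup\rho^*(\psi P_t)\big)(w)\ .
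\end{equation}
The last equality holds by dominated convergence: by Proposition \ref{Pt}, the cochains $\psi P_t$ are uniformly bounded and tend to $\psi$ on every simplex.

\smallskip
\emph{Step 2: we cap $w$ with $\Theta_t$.}
Fix $t$, and let $\Theta_t$ be given by Lemma \ref{lift}. Consider the covering
$$
q\colon\widehat Y=(\wt Y\times V)/G\longrightarrow Y\ .
$$
Let $\sigma$ be a singular $(k+n)$-simplex of $Y$. Choose a lift to $\wt Y$, let $\sigma'$ be the front $k$-face of this lift, and let $x_0,\dots,x_{k+n}\in S$ be the images of its vertices under $\rho$. Writing $\Theta_t[x_k,\dots,x_{k+n}]=\sum_v\theta_v\,v$, we set
$$
\kappa(\sigma)=\sum_{v\in V}\theta_v\,(\sigma',v)\ \in\ C_k(\widehat Y)\ .
$$
Since $\Theta_t$ is equivariant, this is independent of the lift. Since $\Theta_t$ is bounded, $\kappa$ extends to $\ell^1$-chains.

For $k\geq1$ we have $\kappa\partial=\partial\kappa$, by the usual computation for cap products. Indeed, the faces of $\sigma$ of index $i<k$ give the terms of index $i$ in $\partial\kappa(\sigma)$. The remaining faces add up to the term of index $k$, because $\Theta_t\partial[x_{k-1},\dots,x_{k+n}]=0$. Thus $\kappa(w)\in\cl_m(\widehat Y)$ is a cycle. From $\varepsilon\Theta_t=\psi P_t$ we get
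\begin{equation}\label{cap}
\big(p_M^*\alpha\cup\rho^*(\psi P_t)\big)(w)=\alpha\big((p_Mq)_*\kappa(w)\big)\ .
\end{equation}

\smallskip
\emph{Step 3: the right-hand side of \eqref{cap} is zero.}
The space $\widehat Y$ has one component $\widehat Y_F$ for each of the finitely many components $F$ of $\partial\ov M$. Namely, $\widehat Y_F=\wt Y/G_v$, where $v\in V$ lies over $F\times\ov N$, and the stabilizer $G_v$ is the image of $\pi_1(F\times\ov N)$ in $G$. The inclusion of $F\times\ov N$ in $Y$ thus lifts to a map $s\colon F\times\ov N\to\widehat Y_F$ which is surjective on fundamental groups. Let $u$ be the part of $\kappa(w)$ supported in $\widehat Y_F$.

Suppose that $\pi_1(F)\to\pi_1(\ov M)$ has amenable kernel. The kernel of $\pi_1(s)$ lies in the kernel of $\pi_1(F\times\ov N)\to\pi_1(\ov M\times\ov N)$, so it is amenable. By Theorem \ref{known}(3), $u$ is homologous to the image under $s$ of an $\ell^1$-cycle. Hence $(p_Mq)_*u$ is homologous to an $\ell^1$-cycle of $F$, and $\alpha$ vanishes on it.

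Suppose instead that $\pi_1(F)\to\pi_1(\ov M)$ has amenable image. Then $p_Mq|_{\widehat Y_F}$ lifts to a covering of $\ov M$ with amenable fundamental group. By Theorem \ref{known}, $(p_Mq)_*u$ is a boundary in $\cl_*(\ov M)$, and again $\alpha$ vanishes on it.

So \eqref{cap} vanishes for every $t$, and $\omega(w)=0$ by \eqref{limit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{product}]
Let $c_M,c_N$ be summable fundamental cycles of $M,N$. Their shuffle product $c_M\times c_N$ is a locally finite fundamental cycle of $M\times N$ of norm at most $\binom{m+n}{m}\|c_M\|_1\|c_N\|_1$. This gives the upper bound.

Let $E\subseteq\cl_m(\ov M)$ be the sum of the space of boundaries and the space of $\ell^1$-cycles of $\partial\ov M$. By Proposition \ref{tame}, the distance from $c_M$ to $E$ is $\|M\|$. The Hahn--Banach Theorem gives $\alpha\in C^m_b(\ov M)$ such that
$$
\|\alpha\|_\infty\leq1\ ,\qquad\alpha|_E=0\ ,\qquad\alpha(c_M)=\|M\|\ .
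$$
In particular $\alpha$ is a cocycle. We choose $\beta$ for $N$ in the same way.

Alternation does not increase the norm of a cocycle and does not change its values on $\ell^1$-cycles. So we may assume that $\alpha,\beta$ are alternating, and hence vanish on degenerate simplices. Then only one shuffle contributes when $\omega=p_M^*\alpha\cup p_N^*\beta$ is evaluated on a product of simplices, and
$$
\omega(c_M\times c_N)=\alpha(c_M)\beta(c_N)=\|M\|\cdot\|N\|\ .
$$

Let $c$ be any summable fundamental cycle of $M\times N$. By Proposition \ref{tame}, $c-c_M\times c_N$ is homologous in $\cl_*(\ov M\times\ov N)$ to an $\ell^1$-cycle of $Y$. Since $\|\omega\|_\infty\leq1$, Proposition \ref{cup} yields
$$
\|c\|_1\geq\omega(c)=\omega(c_M\times c_N)=\|M\|\cdot\|N\|\ .
$$
Taking the infimum over $c$ proves the lower bound.
\end{proof}

\section{Some exact computations}

We now consider tame manifolds whose boundary splits along amenable subgroups into pieces covered by Corollary \ref{amenabletree}. For these, all summable fundamental cycles define the same reduced $\ell^1$-homology class.

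\subsection{Comparison with the Lipschitz simplicial volume}
For a Riemannian manifold $M$, the \emph{Lipschitz simplicial volume} $\|M\|_\Lip$ is the infimum of the norms of those locally finite fundamental cycles whose simplices have a common Lipschitz constant. Clearly $\|M\|\leq\|M\|_\Lip$.

L\"oh and Sauer \cite[Section 1.1]{LS09a} show that equality holds for closed manifolds. They also prove that, for complete non-positively curved manifolds of finite volume, the ratio $\|M\|_\Lip/\vol(M)$ depends only on the Riemannian universal covering. Hence
\begin{equation}\label{proportionality}
\|M\|_\Lip=c(X)\cdot\vol(M)
\end{equation}
for every complete manifold $M$ of finite volume covered by a symmetric space $X$ of non-compact type.

\begin{prop}\label{lipschitz}
Let the open Riemannian $n$-manifold $M$ be the interior of a compact manifold $\ov M$. If $\|M\|_\Lip<+\infty$ and $\rh_n(\partial\ov M)=0$, then $\|M\|=\|M\|_\Lip$.
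\end{prop}
\begin{proof}
Let $c$ be a summable fundamental cycle with uniformly Lipschitz simplices, and fix $\eta>0$. By Proposition \ref{tame}, the class of $c$ in $\hl_n(M)$ has seminorm $\|M\|$. Finite chains are dense, so there is a finite chain $b$ in $M$ with $\|c+\partial b\|_1\leq\|M\|+\eta$.

The simplices of $b$ and their faces form a finite $\Delta$-complex $L$ with a map $f\colon L\to M$. The Lipschitz ones form a subcomplex $L_0$. Embed $M$ smoothly in a Euclidean space. By coning, extend $f|_{L_0}$ to a map $g$ from $L$ to that space which is Lipschitz on each simplex. Approximate $f-g$ uniformly by a piecewise linear map $g'$ vanishing on $L_0$. Composing $g+g'$ with the retraction of a tubular neighbourhood of $M$, we obtain a map $f'\colon L\to M$ which is Lipschitz on each simplex and equals $f$ on $L_0$.

Let $b'$ be obtained from $b$ by replacing $f$ with $f'$. This substitution of simplices commutes with taking faces and fixes all the simplices of $c$, so $\|c+\partial b'\|_1\leq\|c+\partial b\|_1$. The fundamental cycle $c+\partial b'$ is uniformly Lipschitz. Hence $\|M\|_\Lip\leq\|M\|+\eta$.
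\end{proof}

\subsection{Products of surfaces}

\begin{proof}[Proof of Theorem \ref{surfaces}]
Write $\Sigma_i$ as the interior of a compact surface $\ov\Sigma_i$, and set $Q=\ov\Sigma_1\times\ov\Sigma_2$. The boundary $\partial Q$ is the union of the pieces $\gamma_1\times\ov\Sigma_2$ and $\ov\Sigma_1\times\gamma_2$, where $\gamma_i$ ranges over the boundary circles of $\ov\Sigma_i$. The pieces are glued along the tori $\gamma_1\times\gamma_2$, which are $\pi_1$-injective in them. So $\pi_1(\partial Q)$ is the fundamental group of a graph of groups with edge groups $\Z^2$ and vertex groups of the form $\Z\times F_r$.

Each vertex group acts on the Cayley tree of the free group $F_r$ with stabilizers $\Z$. By Corollary \ref{amenabletree} and Theorem \ref{additivity},
\begin{equation}\label{boundary}
\rh_4(\partial Q)=0\ .
\end{equation}
Give $\Sigma_i$ a complete hyperbolic metric of area $2\pi|\chi(\Sigma_i)|$. Bucher \cite{Buc08} proved that $c(\mathbb H^2\times\mathbb H^2)=3/(2\pi^2)$. By \eqref{proportionality} and Proposition \ref{lipschitz},
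$$
\|\Sigma_1\times\Sigma_2\|=\frac3{2\pi^2}\cdot4\pi^2\,\chi(\Sigma_1)\chi(\Sigma_2)=6\,\chi(\Sigma_1)\chi(\Sigma_2)\ ,
$$
as claimed.
\end{proof}

The same argument applies to the moduli space $\mathcal M_{0,5}$ of spheres with five ordered marked points. This case is not covered by Ji's results on the simplicial volume of moduli spaces \cite{Ji12}.

\begin{cor}
Let $\Sigma$ be an open surface of finite type with $\chi(\Sigma)<0$, and let $\Delta$ be the diagonal of $\Sigma\times\Sigma$. Then $\|(\Sigma\times\Sigma)\setminus\Delta\|\geq6\chi(\Sigma)^2$. In particular, $\|\mathcal M_{0,5}\|\geq6$.
\end{cor}
\begin{proof}
Let $Q=\ov\Sigma\times\ov\Sigma$, and let $Z$ be the union of $\partial Q$ and the diagonal of $Q$. These two subpolyhedra meet along circles which are $\pi_1$-injective in $Q$. So $\pi_1(Z)$ splits over infinite cyclic groups, with vertex groups $\pi_1(\partial Q)$ and $\pi_1(\Sigma)$. By \eqref{boundary} and Theorem \ref{additivity}, $\rh_4(Z)=0$.

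Let $c$ and $c'$ be summable fundamental cycles of $\Sigma\times\Sigma$ and of $(\Sigma\times\Sigma)\setminus\Delta$. If no such $c'$ exists, there is nothing to prove. Apply Lemma \ref{compare} with $K$ the complement of an open regular neighbourhood of $Z$. It shows that $[c]$ and $[c']$ have the same seminorm in $\hl_4(Q)$. Hence $\|c'\|_1\geq\|[c]\|_1=6\chi(\Sigma)^2$, by Proposition \ref{tame} and Theorem \ref{surfaces}. The last assertion is the case $\Sigma=\mathbb C\setminus\{0,1\}$.
\end{proof}

\begin{rem}\label{sharp}
Let $\Sigma$ be the once-punctured torus. It is homotopy equivalent to a graph, so it has an amenable cover of multiplicity $2$. By Proposition \ref{tame}, $\hl_2(\Sigma)$ contains a class of seminorm $2$. Thus Theorem \ref{additivity} and Corollary \ref{covers} fail for $n=2$. Likewise $\Sigma\times\Sigma$ has an amenable cover of multiplicity $3$, and $\hl_4(\Sigma\times\Sigma)$ contains a class of seminorm $6$. Thus Corollary \ref{covers} fails for multiplicity $3$.
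\end{rem}

\subsection{Split groups of rank two}

\begin{proof}[Proof of Theorem \ref{split}]
Let $M=\Gamma\backslash X$ and $n=\dim X\geq4$. By \eqref{proportionality} and Proposition \ref{lipschitz}, it suffices to show that $\rh_n(\partial\ov M)=0$, where $\ov M=\Gamma\backslash\ov X$ is the Borel--Serre compactification.

We recall its structure from \cite[Sections 7--9]{BS73}. The boundary of $\ov X$ is the disjoint union of open cells $e(\mathbf P)$, indexed by the proper parabolic $\Q$-subgroups of $\mathbf G$. The closure of $e(\mathbf P)$ is a contractible manifold, and is the union of the $e(\mathbf P')$ with $\mathbf P'\subseteq\mathbf P$. The stabilizer of $e(\mathbf P)$ is $\Gamma_{\mathbf P}=\Gamma\cap\mathbf P(\Q)$.

Since $\mathbf G$ is split of rank two, a proper parabolic $\Q$-subgroup is either maximal or a Borel subgroup $\mathbf B$, and each $\mathbf B$ lies in exactly two maximal ones. So $\partial\ov M$ is obtained by gluing the manifolds $\Gamma_{\mathbf P}\backslash\ov{e(\mathbf P)}$, with $\mathbf P$ maximal, along their boundary components $\Gamma_{\mathbf B}\backslash e(\mathbf B)$. The fundamental group of each component of $\partial\ov M$ is therefore that of a graph of groups with vertex groups $\Gamma_{\mathbf P}$ and edge groups $\Gamma_{\mathbf B}$. The edge groups are solvable, hence amenable.

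A maximal $\mathbf P$ admits a surjective $\Q$-morphism onto $\mathrm{PGL}_2$ with solvable kernel. The image of $\Gamma_{\mathbf P}$ is arithmetic \cite[Section 8]{Bor69}, so it is commensurable with $\mathrm{PGL}_2(\Z)$. Being finitely generated and virtually free, this image acts on a tree with finite stabilizers \cite{KPS73}. Thus $\Gamma_{\mathbf P}$ acts on a tree with amenable stabilizers, and $\rh_n(\Gamma_{\mathbf P})=0$ by Corollary \ref{amenabletree}. Theorem \ref{additivity} now gives $\rh_n(\partial\ov M)=0$.
\end{proof}

\begin{rem}
Our bound on the homotopies $hP_t$ diverges as $t\to0$. The method therefore shows that bounded cocycles vanish on $\ell^1$-cycles, and not that they have bounded primitives. It does not decide whether $H^4_b(F_2)=0$. It also does not compute the relative simplicial volume of $\ov\Sigma_1\times\ov\Sigma_2$, which is at most the number in Theorem \ref{surfaces}. The general non-split case of $\Q$-rank two is not settled here.
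\end{rem}

\end{document}
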